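\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[in]{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{pp}[thm]{}
\numberwithin{equation}{thm}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fp}{\mathfrak{p}}
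\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\scn}{\mathrm{sc}}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}

\begin{document}

\title{Purity for norms of reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14L15; Secondary 13H05, 14C15, 14F22, 14M10.}
\keywords{Grothendieck--Serre conjecture, linkage, purity, regular local ring, torsor.}

\begin{abstract}
Colliot-Th\'el\`ene and Sansuc asked whether a torsor under a reductive group over
the fraction field of a regular local ring extends to the ring as soon as it extends
in codimension $1$. For $\PGL_n$ this amounts to purity for the Brauer group. Over an
arbitrarily ramified regular local ring of mixed characteristic, we reduce the question
to adjoint groups, answer it for groups of inner type $A$, and reduce the
Grothendieck--Serre conjecture to simply connected groups. These results follow from
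purity for the cokernel of a map from a reductive group to a torus, a theorem of Panin
in equal characteristic. In place of presentation lemmas, which are not available in the
ramified case, we use complete intersection models and linkage.
\end{abstract}

\maketitle
\tableofcontents

\section{The purity question of Colliot-Th\'el\`ene and Sansuc}

Let $R$ be a regular local ring with fraction field $K$, and let $G$ be a reductive
$R$-group scheme. Call a $G$-torsor over $K$ \emph{unramified} if it extends to $R_\fp$
for every prime $\fp\subset R$ of height $1$. Colliot-Th\'el\`ene and Sansuc asked in
\cite[6.4]{CTS79} whether every unramified torsor extends to $R$. The companion conjecture
of Grothendieck and Serre predicts that a $G$-torsor over $R$ that is trivial over $K$ is
trivial (see \cite{Ces22} for a survey of both problems). For $G=\PGL_n$, the first problem
comes down to purity for the Brauer group, whose proof was completed in \cite{Ces19}. That
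theorem is unusual in that it needs no assumption on the ramification of $R$. In the same
generality, we show that neither problem is affected by the center of $G$, in the following sense.

\begin{thm}[\S\ref{pf-purity}]\label{thm-purity}
Let $R$ be a regular local ring whose fraction field $K$ has characteristic $0$, and let $G$
be a reductive $R$-group. An unramified $G$-torsor over $K$ extends to $R$ if and only if its
induced $G^{\ad}$-torsor does. If $G^{\ad}$ is a product of groups $\PGL_1(D)$ for Azumaya
$R$-algebras $D$, for instance, if $G=\SL_1(D)/\mu_m$, then every unramified $G$-torsor extends to $R$.
\end{thm}

\begin{thm}[\S\ref{pf-GS}]\label{thm-GS}
For $R$ and $G$ as in Theorem \ref{thm-purity}, every generically trivial $G$-torsor over $R$
is induced from a generically trivial torsor under the simply connected cover $G^{\scn}$ of the
derived group of $G$. In particular, the Grothendieck--Serre conjecture for $G^{\scn}$ over $R$
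implies it for $G$ over $R$.
\end{thm}

Both theorems rest on the following purity result, which is the main theorem of this paper.

\begin{thm}[\S\ref{pf-main}]\label{thm-main}
Let $R$ be a regular local ring whose fraction field $K$ has characteristic $0$, and let
$\nu\colon G\to T$ be a morphism from a reductive $R$-group to an $R$-torus. Then
\[
T(R)\cdot\nu(G(K))\;=\;\bigcap_{\fp\ \text{of height}\ 1}T(R_\fp)\cdot\nu(G(K))
\qquad\text{in}\qquad T(K).
\]
\end{thm}

This covers reduced norms of Azumaya algebras, spinor norms, and similarity factors of quadratic
and hermitian forms, with no restriction on the residue characteristic. It applies equally to
groups of exceptional type. The earlier results in this direction are as follows.

\begin{enumerate}[label={\upshape(\roman*)}]
\item For $\dim R\le 2$, unramified torsors extend to $R$ by \cite[6.13]{CTS79}. The
Grothendieck--Serre conjecture holds for tori by \cite[4.1]{CTS87} and for $\dim R\le1$ by
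\cite{Nis84}, \cite{Guo22}.
\item For $R$ containing a field and $\nu$ smooth with a reductive kernel, Theorem \ref{thm-main}
is due to Panin \cite{Pan20}, who deduced Theorem \ref{thm-GS} for such $R$. This was a step in
the proof of the equal characteristic case of the Grothendieck--Serre conjecture (see also
\cite{FP15}). The case of reduced norms goes back to \cite{CTO92}.
\item For unramified $R$ of mixed characteristic, \v{C}esnavi\v{c}ius and Fedorov \cite{CF23} reduced
the Grothendieck--Serre conjecture to simply connected groups with the help of purity for the Brauer
group. Liu \cite{Liu26} has since proved the conjecture for all unramified $R$.
\item For ramified $R$, Guo \cite{Guo26} treats the Grothendieck--Serre conjecture for
quasi-split groups in dimension $2$.
\end{enumerate}

Of these, we use only the two cases of the Grothendieck--Serre conjecture listed in (i). We fall
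short of the two general problems themselves: for ramified $R$, we prove neither the
Grothendieck--Serre conjecture for simply connected groups nor purity for adjoint groups beyond
inner type $A$.

The arguments for (ii) and (iii) fiber $\Spec R$ into smooth curves, which is impossible for a
general ramified $R$. Our argument has three steps. In \S\ref{sec-lci}, we dominate a given integral
scheme by a birational model that is a local complete intersection. The model is a tropical
compactification in the sense of Tevelev \cite{Tev07}. Its coordinates are obtained by closing a
finite set of polynomials under derivatives and remainders, as in Cohen's decision procedure
\cite{Coh69}, and they are analyzed by means of key polynomials \cite{Mac36}, \cite{NS18}. In
\S\ref{sec-link}, we use such models to move cycles on smooth projective $R$-schemes off the closed
fiber. For this, we repeatedly pass to the residual scheme of a general complete intersection, a
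device familiar from Hironaka's work on smoothing cycles \cite{Hir68}. In \S\ref{sec-norms}, we apply
the result to schemes of parabolic subgroups, and we turn rational equivalences on them into elements
of $G(K)$ by the norm principle of Gille \cite{Gil97} and Merkurjev \cite{Mer96}.

\begin{pp}\textbf{Notation and conventions.}\label{conv}
Reductive groups have connected fibers, and cohomology is fppf. A Noetherian scheme is \emph{lci}
if its local rings are complete intersections. Such a scheme is Cohen--Macaulay, and its closed
immersions into regular schemes are regular immersions. For a scheme $X$ of finite type over a regular
domain $A$ and a point $x\in X$ over $\fp\subset A$, we set
\[
\delta(x):=\trdeg(k(x)/k(\fp))-\dim A_\fp .
\]
The word ``dimension'' refers to this dimension function, except when applied to a ring, a cone, or a
closed fiber. Thus, $\Spec A$ has dimension $0$ and its prime divisors have dimension $-1$. We grade
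the Chow groups $\CH_e(X)$ accordingly, and we use their basic properties from \cite[\S20.1]{Ful98}
and the chapter on Chow homology in \cite{SP}.
\end{pp}

\section{Passage to a complete intersection model}\label{sec-lci}

In this section, $\Lambda$ is $\bZ_{(p)}$ or a prime field, and $k_0:=\Frac\Lambda$. The goal is the
following auxiliary statement.

\begin{prop}\label{lci-model}
Every integral, quasi-projective $\Lambda$-scheme $Z$ admits a projective, birational morphism
$Z'\to Z$ with $Z'$ integral and lci.
\end{prop}

\begin{pp}\textbf{Toric compactifications.}
All fans will be complete, smooth, and projective. For a fan $\Sigma$ in $\bZ^N$, let $P_\Sigma$ be its
toric $\Lambda$-scheme, and let $O_\sigma\subset P_\Sigma$ be the orbit of a cone $\sigma$. In the affine chart
of $\sigma$, this orbit is cut out by $\dim\sigma$ coordinates, which we call the \emph{boundary equations}.
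Any fan may be refined so that it contains a given rational ray, and so that each of finitely many given
rational linear forms has a constant sign ($+$, $0$, or $-$) on the relative interior of each cone.

Let $F/k_0$ be a field extension generated by a tuple $\varphi\in(F^\times)^N$. A \emph{monomial} in $\varphi$
is an element of the subgroup of $F^\times$ that $\varphi$ generates. Let $X_\Sigma(\varphi)\subset P_\Sigma$ be
the schematic image of the map $\varphi\colon\Spec F\to\bG_m^N\subset P_\Sigma$. It is an integral, projective
$\Lambda$-scheme with function field $F$.
\end{pp}

\begin{defn}
The fan $\Sigma$ is \emph{good for $\varphi$} if $X_\Sigma(\varphi)$ is lci and, for every cone $\sigma$, the
boundary equations form a regular sequence at each point of $X_\Sigma(\varphi)\cap O_\sigma$. The tuple $\varphi$
is \emph{good} if some fan is good for it.
\end{defn}

\begin{lemma}\label{base-change}
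Let $\Sigma$ be good for $\varphi$, let $r\ge0$, and let $\Sigma'$ be a fan in $\bZ^N\times\bZ^r$ each of whose
cones projects into a cone of $\Sigma$. Then $\Sigma'$ is good for the tuple $\varphi':=(\varphi,y_1,\dots,y_r)$
in $F(y_1,\dots,y_r)$, and
\[
X_{\Sigma'}(\varphi')=X_\Sigma(\varphi)\times_{P_\Sigma}P_{\Sigma'}.
\]
In particular, every refinement of $\Sigma$ is good for $\varphi$.
\end{lemma}

\begin{proof}
Set $X:=X_\Sigma(\varphi)$, and let $X'$ be the fiber product. Since $P_\Sigma$ is smooth, $X'$ is locally cut out
by $N$ equations in the lci scheme $X\times_\Lambda P_{\Sigma'}$, which has pure dimension $\delta(X)+N+r$. For a cone
$\sigma'\in\Sigma'$, let $\sigma\in\Sigma$ be the smallest cone that contains its image. The map
$O_{\sigma'}\to O_\sigma$ is surjective on cocharacter lattices, so it is a projection off a product of tori. Thus,
\begin{equation}\label{strata}
X'\cap O_{\sigma'}=(X\cap O_\sigma)\times_{O_\sigma}O_{\sigma'}
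\end{equation}
is either empty or of pure dimension $\delta(X)+r-\dim\sigma'$. It follows that, at each point of
$X'\cap O_{\sigma'}$, the $N$ equations together with the boundary equations form a regular sequence. Therefore,
$X'$ is lci and its integral open $(X\cap\bG_m^N)\times\bG_m^r$ is schematically dense.
\end{proof}

For $Q\in F[t]$, define the Hasse derivatives $\partial_eQ$ by $Q(t+s)=\sum_e(\partial_eQ)(t)s^e$. For monic
nonconstant $Q$, the \emph{$Q$-adic expansion} of $H\in F[t]$ is the unique expression $H=\sum_ea_eQ^e$ with
$\deg a_e<\deg Q$.

\begin{lemma}\label{closure}
Every finite set $\mathcal Q$ of monic nonconstant polynomials in $F[t]$ is contained in a list
$t=Q_1,Q_2,\dots,Q_m$ of distinct monic polynomials of nondecreasing degrees for which there is a finite set
$C\subset F^\times$ with the following property. Each nonzero $\partial_eQ_i$ with $e\ge1$, and each nonzero
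coefficient of the $Q_j$-adic expansion of $Q_i$ with $j<i$, has the form $c$ or $cQ_l$ with $c\in C$. If one element
of $\mathcal Q\cup\{t\}$ has a larger degree than all the others, then it may be taken to be $Q_m$.
\end{lemma}

\begin{proof}
Adjoin $t$, and then go through the degrees $d$ in descending order. For each $Q$ of degree $d$ in the current set,
consider its derivatives and the $Q$-adic coefficients of all the members of degree $\ge d$. Adjoin the monic multiples
of the nonconstant ones among these. They all have degree $<d$, so the process ends. We let $C$ consist of the
leading coefficients of the nonzero polynomials that were considered.
\end{proof}

The following proposition is the inductive step.

\begin{prop}\label{step}
In the setting of Lemma \ref{closure}, let $\varphi$ be a good tuple in $F$ such that the elements of $C$ are
monomials in $\varphi$.
\begin{enumerate}[label={\upshape(\alph*)}]
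\item For $1\le i\le m$, the tuple $(\varphi,Q_1,\dots,Q_i)$ in $F(t)$ is good.
\item If $m\ge2$ and $Q_m$ is irreducible, then the tuple $(\varphi,Q_1,\dots,Q_{m-1})$ in $F[t]/(Q_m)$ is good.
\end{enumerate}
\end{prop}

\begin{proof}
The case $i=1$ of (a) follows from Lemma \ref{base-change}. Thus, we fix $i\ge2$, assume that
$\psi:=(\varphi,Q_1,\dots,Q_{i-1})$ is good, and set $H:=Q_i$. We treat the two parts together, as follows.
\begin{itemize}
\item For (a), let $y$ be a new variable, and set $X:=X_\Sigma(\psi,y)$ and $\theta:=y$.
\item For (b), take $i=m$, and set $X:=X_\Sigma(\psi)$ and $\theta:=0$.
\end{itemize}
In both cases $\Sigma$ is a good fan, which we may refine at will by Lemma \ref{base-change}.

Let $U$ be the intersection of $X$ with the torus, and let $V\subset U$ be cut out by $\theta-H$. The nonzero coefficients
of the $Q_j$ are monomials in $\varphi$, so $\Spec\Lambda[\psi^{\pm1}]$ is open in $\Spec\Lambda[\varphi^{\pm1}][t]$. Thus, $V$
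is integral: in (a) it is a graph, and in (b) it is a nonempty open in the spectrum of the domain
$\Lambda[\varphi^{\pm1}][t]/(H)$. The closure $\ov V\subset X$ is the scheme $X_\Sigma$ of the tuple that we wish to prove good.

\emph{The choice of an equation.} For $j<i$, write $H=\sum_ea_{j,e}Q_j^e$ for the $Q_j$-adic expansion. The nonzero
$a_{j,e}$ and $\partial_eQ_j$ are monomials in $\psi$, and we fix a monomial expression for each of them. A vector $u$ in the
ambient space of $\Sigma$ then assigns a weight $u(-)$ to each of them, and we set
\[
\epsilon_j(u):=\max_{e\ge1,\ \partial_eQ_j\ne0}\ \frac{u(Q_j)-u(\partial_eQ_j)}{e}.
\]
We refine $\Sigma$ so that, on the relative interior of each cone, the order relations between all these fractions are
constant, and so are the order relations between the weights of the nonzero terms $\theta$ and $a_{j,e}Q_j^e$.

Fix a cone $\sigma\neq0$. Let $j<i$ be the \emph{smallest} index for which $\epsilon_j$ is maximal on the relative interior of
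$\sigma$. Among the nonzero terms $\theta,a_{j,0},a_{j,1}Q_j,\dots$, let $M$ be one of minimal weight there. Then
\[
g:=\frac{\theta-\sum_ea_{j,e}Q_j^e}{M}=\frac{\theta-H}{M}
\]
is a regular function on the part of $X$ that lies in the affine chart of $\sigma$. We claim that
\begin{equation}\label{claim}
g\ \text{ vanishes at no generic point $\zeta$ of }\ X\cap O_\sigma .
\end{equation}
Grant this. Since $X\cap O_\sigma$ is Cohen--Macaulay, at each of its points $x$ with $g(x)=0$ the boundary equations and $g$ form
a regular sequence. Hence, near $x$, the zero scheme of $g$ is lci and the boundary equations form a regular sequence on it.
In particular, near $x$ it is the schematic closure of its intersection with the torus, that is, it agrees with $\ov V$. Since $V$
itself is a Cartier divisor in $U$, the proposition follows.

\emph{A valuation at $\zeta$.} To prove \eqref{claim}, refine $\Sigma$ so that it contains a ray $\rho$ in the relative interior of
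$\sigma$. By \eqref{strata}, on the resulting model there is a generic point $\zeta'$ of the stratum of $\rho$ that lies over $\zeta$.
This point has codimension $1$. Let $w$ be a discrete valuation of the function field $L$ of $X$ that dominates the local ring of
$\zeta'$. On monomials, $w$ is a positive multiple of the weight given by $\rho$, and the residues of the monomials of value $0$ generate
$k(\zeta')$ over the prime field. We need to show that $w(g)=0$.

For a valued field $L'$, let $\wt{L'}$ be the fraction field of its associated graded ring, and let $\ini(x)\in\wt{L'}$ be the initial form
of a nonzero $x\in L'$. Elements with algebraically independent initial forms are algebraically independent, so
$\trdeg(\wt{L''}/\wt{L'})\le\trdeg(L''/L')$ for every extension $L''/L'$ of valued fields. Set $d:=\trdeg(L/k_0)$. If $w$ is nontrivial on $k_0$,
then $k(\zeta')$ has transcendence degree $d$ over $\bF_p$. Otherwise it has transcendence degree $d-1$ over $k_0$, and some monomial has a nonzero
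value. In either case, the initial forms of the coordinates generate a field of the maximal possible transcendence degree $d$ over $\wt{k_0}$.
Consequently,
\begin{enumerate}[label={\upshape(\arabic*)}]
\item in case (a), $\ini(y)$ is transcendental over $\wt{F(t)}$;
\item in both cases, $\ini(Q_l)$ is transcendental over $\wt F$ for some $l<i$.
\end{enumerate}

\emph{Detecting transcendence.} Extend $w$ from $F(t)$ to $\ov F(t)$, where $\ov F$ is an algebraic closure of $F$. The Newton polygon of
$Q_l(t+s)$, as a polynomial in $s$, shows that
\[
\epsilon_l(w)=\max\{w(t-\alpha)\ :\ \alpha\in\ov F,\ Q_l(\alpha)=0\}.
\]
By (2), there is an $\alpha_0\in\ov F$ such that $\tau:=\ini(t-\alpha_0)$ is transcendental over $\wt F$. Set $b:=w(t-\alpha_0)$. For $\alpha\in\ov F$,
there is no cancellation in the sum $(t-\alpha_0)+(\alpha_0-\alpha)$, so $w(t-\alpha)\le b$. If the inequality is strict, then $\ini(t-\alpha)$ is
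algebraic over $\wt F$. Otherwise $\ini(t-\alpha)$ is the sum of $\tau$ and an algebraic element. Multiplying over the roots of $Q_l$, we find that
$\epsilon_l(w)\le b$, with equality if and only if $\ini(Q_l)$ is transcendental over $\wt F$.

By (2) and the choice of $j$, we conclude that $\ini(Q_j)$ is transcendental over $\wt F$, whereas $\ini(Q_l)$ is algebraic for $l<j$. Each nonzero
$a_{j,e}$ has the form $c$ or $cQ_l$ with $\deg Q_l<\deg Q_j$, so with $l<j$, and hence its initial form is algebraic over $\wt F$. Together with (1),
this shows that the initial forms of the terms of minimal value in $\theta-\sum_ea_{j,e}Q_j^e$ do not cancel. Thus, $w(g)=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lci-model}]
We may assume that $Z$ is closed in some $\bP^M_\Lambda$ and, after replacing $\Lambda$ by $\bF_p$ if needed, that $Z$ dominates $\Spec\Lambda$.

We first note that, for $F=k_0(t_1,\dots,t_n)$, any finitely many elements of $F^\times$ are monomials in some good tuple. For $n=0$, the scheme
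$X_\Sigma(\varphi)$ is $\Spec\Lambda$. The fan $\Sigma$ is good as soon as the $p$-adic valuation vector of $\varphi$ lies on one of its rays or is zero,
and there is no condition if $\Lambda$ is a field. The passage from $n$ to $n+1$ follows from Lemma \ref{closure} and Proposition \ref{step}~(a).

The same holds for the function field of $Z$. Indeed, $k_0$ is perfect, so this field is either such an $F$ or has the form $F[t]/(H)$ with $H$ monic,
irreducible, and of degree $\ge2$. In the latter case, we represent the given elements by polynomials of degree $<\deg H$ and apply
Proposition \ref{step}~(b) with $Q_m=H$.

Thus, there is a good tuple $\varphi$ in the function field of $Z$ such that the nonzero homogeneous coordinates of the generic point of $Z$ are monomials
in $\varphi$. Refine a good fan $\Sigma$ so that on each cone one of these monomials has minimal weight. Then the birational map from $X_\Sigma(\varphi)$ to $Z$
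is a morphism, and we take $Z':=X_\Sigma(\varphi)$.
\end{proof}

\section{Passage to an empty closed fiber}\label{sec-link}

Over a local ring, a proper scheme with an empty closed fiber is empty. We show that linkage lowers the dimension of the closed fiber of an lci scheme of
negative dimension. The dimension convention is that of \S\ref{conv}.

\begin{prop}\label{linkage}
Let $R$ be a regular local ring with an infinite residue field $k$, let $P$ be a smooth, projective $R$-scheme, and let $f\colon Y\to P$ be an $R$-morphism
from a projective $R$-scheme $Y$ that is lci and of pure dimension $e<0$. Then
\[
f_*[Y]=0\qquad\text{in}\qquad\CH_e(P).
\]
\end{prop}

\begin{proof}
We may assume that $P$ is connected. We induct on the dimension $m$ of the closed fiber $Y_k$, the case $Y_k=\emptyset$ being trivial. Use $f$ and a projective
embedding of $Y$ to embed $Y$ into $P':=P\times_R\bP^M_R$, and let $n$ be the relative dimension of $P'$. Since $P'$ is regular, this is a regular immersion of
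codimension
\[
c=n-e>n.
\]
The blowup $b\colon B\to P'$ along $Y$ is lci of pure dimension $n$, and its exceptional divisor $E$ is a $\bP^{c-1}$-bundle over $Y$. In particular,
\[
\dim B_k\le\max(n,\,m+c-1)=m+c-1.
\]
Choose a very ample line bundle $\mathcal H$ on $P'$ such that $\mathcal L:=(b^*\mathcal H)(-E)$ is globally generated.

Since $k$ is infinite, a finitely generated $R$-module is not a finite union of proper submodules. Thus, we may successively choose sections $s_1,\dots,s_c$ of
$\mathcal L$ such that $s_i$ vanishes at no generic point of $V(s_1,\dots,s_{i-1})$ and at no generic point of the closed fiber of this scheme. Since $B$ is
Cohen--Macaulay, $Y':=V(s_1,\dots,s_c)$ is then lci, projective, and of pure dimension $e$ (or empty), with
\[
\dim Y'_k\le m-1\qquad\text{and}\qquad[Y']=c_1(\mathcal L)^c\cap[B].
\]
The projective bundle formula shows that $b_*(c_1(\cO(-E))^j\cap[B])$ vanishes for $0<j<c$ and equals $-[Y]$ for $j=c$. Therefore,
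\[
b_*[Y']=c_1(\mathcal H)^c\cap[P']-[Y].
\]
The first term on the right vanishes: since $c>n$, we may choose $c$ sections of $\mathcal H$ with no common zero on $P'_k$, and so with no common zero on $P'$.
Thus, $[Y]=-b_*[Y']$ in $\CH_e(P')$. It remains to push forward to $P$ and apply the inductive hypothesis to $Y'\to P$.
\end{proof}

\begin{cor}\label{moving}
For a regular local ring $R$ essentially of finite type over $\bZ$ and a smooth, projective $R$-scheme $P$, we have $\CH_{-1}(P)=0$.
\end{cor}

\begin{proof}
Let $Z\subset P$ be an integral closed subscheme of dimension $-1$. By spreading out and Proposition \ref{lci-model}, there is a projective, birational morphism
$Y\to Z$ with $Y$ integral and lci. The class $[Y]$ pushes forward to $[Z]$, so Proposition \ref{linkage} suffices if the residue field is infinite.

If the residue field is finite, fix a prime $\ell$ and a tower of finite, \'etale, local $R$-algebras $R_i$ of degrees $\ell^i$. Their union $R_\infty$ is a regular
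local ring with an infinite residue field, and $Y_{R_\infty}$ is lci of pure dimension $-1$. Hence $[Z_{R_\infty}]=0$ and, by a limit argument, $[Z_{R_i}]=0$ for some
$i$. Pushing forward gives $\ell^i[Z]=0$. By using two distinct primes $\ell$, we get $[Z]=0$.
\end{proof}

\section{Purity for norms}\label{sec-norms}

We recall the Cartan decomposition of Bruhat--Tits theory in the hyperspecial case (see \cite[4.4.3]{BT72} and \cite{BT84}). For a reductive group $G$ over a complete
discrete valuation ring $\cO$ with a uniformizer $\varpi$,
\begin{equation}\label{cartan}\tag{$*$}
G(\Frac\cO)=\bigcup_{\lambda\colon\bG_{m,\cO}\to G}G(\cO)\,\lambda(\varpi)\,G(\cO).
\end{equation}

\begin{lemma}\label{special}
Let $A$ be a regular local ring with residue field $k$, and let $\nu\colon G\to T$ be a morphism from a reductive $A$-group to an $A$-torus. If $a\in T(A)$ lies in
$\nu(G(\Frac A))$, then its image in $T(k)$ lies in $\nu(G(k))$.
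\end{lemma}

\begin{proof}
By dividing out regular parameters one at a time, we reduce to the case of a discrete valuation ring, which we may assume to be complete. By \eqref{cartan}, we have
$a\in\nu(G(A))\cdot\nu\lambda(\varpi)$ for some cocharacter $\lambda$. Then $\nu\lambda(\varpi)\in T(A)$, which forces $\nu\lambda$ to be trivial. Thus, $a\in\nu(G(A))$.
\end{proof}

The next lemma is a special case of the norm principle for $R$-trivial elements \cite{Gil97}, \cite{Mer96}. We include the short proof for convenience.

\begin{lemma}\label{norm-pr}
Let $K$ be a field of characteristic $0$, let $\nu\colon G\to T$ be a morphism from a reductive $K$-group to a $K$-torus, let $L/K$ be a finite extension, and let
$\lambda\colon\bG_{m,L}\to G_L$ be a cocharacter. Then
\[
N_{L/K}(\nu\lambda(x))\in\nu(G(K))\qquad\text{for every}\qquad x\in L^\times.
\]
\end{lemma}

\begin{proof}
We may assume that $L\ne K$. Every element of $L^\times$ is a quotient of two primitive elements, so we may also assume that $x$ is primitive. Then so is $t:=x/(x-1)$.
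Let $z\in\bA^1_K=\Spec K[s]$ be the closed point that $t$ defines, so that the completed local ring at $z$ is $L[[s-t]]$. Use $\lambda(s-t)$ to glue the trivial torsors
over $\bA^1_K\setminus z$ and over $L[[s-t]]$. By the Raghunathan--Ramanathan theorem \cite{RR84}, the resulting generically trivial $G$-torsor over $\bA^1_K$ is trivial.
Thus, there is a
\[
\gamma\in G(\bA^1_K\setminus z)\qquad\text{with}\qquad\gamma\in\lambda(s-t)\,G(L[[s-t]]).
\]
The quotient of $\nu(\gamma)$ by $N_{L/K}(\nu\lambda(s-t))$ is regular at $z$. It is therefore a morphism $\bA^1_K\to T$, and so it is constant. Since $x=(0-t)/(1-t)$, by
comparing the values at $s=0$ and $s=1$ we get $N_{L/K}(\nu\lambda(x))=\nu(\gamma(0)\gamma(1)^{-1})$.
\end{proof}

The key point is that the contribution of one prime divisor can be realized globally without creating poles along any other.

\begin{prop}\label{one-prime}
Let $R$ be a regular local ring essentially of finite type over $\bZ$ whose fraction field $K$ has characteristic $0$, and let $\nu\colon G\to T$ be a morphism from a reductive
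$R$-group to an $R$-torus. Let $\fp\subset R$ be a prime of height $1$, let $\cO$ be the completion of $R_\fp$, let $\varpi\in\cO$ be a uniformizer, and let
$\lambda\colon\bG_{m,\cO}\to G_\cO$ be a cocharacter. There is a $b\in\nu(G(K))$ such that
\[
b\in\nu\lambda(\varpi)\,T(\cO)\qquad\text{and}\qquad b\in T(R_\fq)\quad\text{for every prime $\fq\ne\fp$ of height $1$.}
\]
\end{prop}

\begin{proof}
The scheme $\mathrm{Par}$ of parabolic subgroups of $G$ is smooth and projective over $R$ (see \cite[XXVI, 3.3]{SGA3}). Let $S$ be the radical of the maximal reductive quotient
of the universal parabolic. It is a torus over $\mathrm{Par}$, and it is isotrivial because $\mathrm{Par}$ is regular (see \cite[X, 5.16]{SGA3}). Thus, the scheme $\mathcal F$
of cocharacters of $S$ is a disjoint union of finite \'etale $\mathrm{Par}$-schemes. The map $\nu$ kills the unipotent radical of the universal parabolic, so the universal
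cocharacter of $S$ gives a cocharacter $\chi$ of $T_{\mathcal F}$. A parabolic subgroup over a field has a Levi subgroup, so
\begin{equation}\label{lifts}
\text{for every field-valued point of $\mathcal F$, the pullback of $\chi$ lifts to a cocharacter of $G$.}
\end{equation}

The reduction of $\lambda$ to $k(\fp)$ defines a parabolic, and it is central in a Levi subgroup of that parabolic. It therefore gives a $k(\fp)$-point $x$ of $\mathcal F$ at which
$\chi$ is the reduction of $\nu\lambda$. The connected component $P\subset\mathcal F$ that contains $x$ is smooth and projective over $R$. The cocharacter $\chi$ maps $P$ to a connected
component $\Spec R'$ of the scheme of cocharacters of $T$. Here $R'$ is a finite \'etale $R$-algebra and a domain. Let $K'$ be its fraction field, and write $\chi$ also for the
tautological cocharacter of $T_{R'}$. The image $\fp'\subset R'$ of $x$ is a prime over $\fp$ with residue field $k(\fp)$.

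The closure $Z\subset P$ of $x$ has dimension $-1$. By Corollary \ref{moving},
\[
[Z]=\sum_i\dv(f_i)
\]
for some integral closed subschemes $W_i\subset P$ of dimension $0$ and nonzero rational functions $f_i$ on $W_i$. We push this equality forward to $\Spec R'$. The $W_i$ that do not
dominate $\Spec R'$ contribute nothing. The others have function fields $L_i$ that are finite over $K'$, and we get
\[
[\fp']=\dv(g)\qquad\text{with}\qquad g:=\prod_iN_{L_i/K'}(f_i),
\]
the product being over the dominant $W_i$. In other words, $g$ generates $\fp'$. By \eqref{lifts} and Lemma \ref{norm-pr},
\[
b:=N_{K'/K}(\chi(g))=\prod_iN_{L_i/K}(\chi(f_i))\in\nu(G(K)).
\]
For $\fq\ne\fp$ of height $1$, the element $g$ is a unit in $R'\otimes_RR_\fq$, so $b\in T(R_\fq)$. Moreover, $R'\otimes_R\cO\cong\cO\times R''$, where the first factor corresponds to
$\fp'$. The element $g$ is a uniformizer in the first factor and a unit in the second. Over the first factor $\chi=\nu\lambda$, because these cocharacters of a torus agree over the
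residue field. Thus, $b\in\nu\lambda(\varpi)T(\cO)$.
\end{proof}

\begin{pp}\textbf{Proof of Theorem \ref{thm-main}.}\label{pf-main}
Let $a\in T(K)$ lie in the intersection. First, suppose that $R$ is essentially of finite type over $\bZ$. There are only finitely many primes $\fp$ of height $1$ with
$a\notin T(R_\fp)$. For each of them, \eqref{cartan} shows that $a\in\nu\lambda(\varpi)T(\widehat{R_\fp})$ for some cocharacter $\lambda$, and Proposition \ref{one-prime} then supplies a
$b_\fp\in\nu(G(K))$. The element $a\prod_\fp b_\fp^{-1}$ lies in $T(R_\fq)$ for every $\fq$ of height $1$. Since $R$ is normal and $T$ is affine, it lies in $T(R)$, as desired.

In general, by a theorem of Popescu \cite{Pop19}, the ring $R$ is a filtered direct limit of regular local rings $R_i$ that are essentially of finite type over $\bZ$. After localizing, we may
assume that the maps $R_i\to R$ are local. Write $a\in T(R[1/h])$, where $h=\prod_jh_j$ is a product of pairwise nonassociate prime elements. By assumption, there are
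\[
g_j\in R\setminus h_jR,\qquad t_j\in T(R[1/g_j]),\qquad\gamma_j\in G(R[1/(g_jh)])\qquad\text{with}\qquad a=t_j\,\nu(\gamma_j).
\]
These data, along with $G$, $T$, and $\nu$, descend to some $R_i$, whose fraction field $K_i$ has characteristic $0$. Since $R_i\to R$ is local, each $h_j$ is irreducible, and hence prime, in $R_i$.
It does not divide $g_j$ there. Thus, $a$ lies in the intersection formed for $R_i$, and by the case already treated,
\[
at^{-1}\in\nu(G(K_i))\qquad\text{for some}\qquad t\in T(R_i).
\]
The kernel $\fq$ of $R_i\to R$ does not contain $h$, so $at^{-1}\in T((R_i)_\fq)$. By Lemma \ref{special}, the image of $at^{-1}$ in $T(k(\fq))$ lies in $\nu(G(k(\fq)))$. Since $k(\fq)\subset K$, we
conclude that $a\in T(R)\,\nu(G(K))$. \qed
\end{pp}

\section{Conclusions about torsors}

Throughout this section, $R$ is a regular local ring whose fraction field $K$ has characteristic $0$. Let $G$ be a reductive $R$-group, let $Z\subset G$ be a central closed subgroup of multiplicative
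type, and set $\ov G:=G/Z$. The group $Z$ need not be smooth. The connecting map
\[
\partial\colon\ov G(K)\to H^1(K,Z)
\]
is a homomorphism, and the fibers of $H^1(K,Z)\to H^1(K,G)$ are the cosets of its image. We begin by restating Theorem \ref{thm-main} in these terms.

\begin{thm}\label{central}
\
\begin{enumerate}[label={\upshape(\alph*)}]
\item The map $H^2(R,Z)\to H^2(K,Z)$ is injective.
\item If $z\in H^1(K,Z)$ lies in $\operatorname{Im}(H^1(R_\fp,Z))+\partial(\ov G(K))$ for every prime $\fp$ of height $1$, then it lies in $\operatorname{Im}(H^1(R,Z))+\partial(\ov G(K))$.
\end{enumerate}
\end{thm}

\begin{proof}
Since $R$ is normal, $Z$ splits over a finite \'etale Galois cover. Its character module is a quotient of a free module over the group ring, so there is an exact sequence
\[
1\to Z\to P\to T\to1,
\]
in which $T$ is a torus and $P$ is a product of Weil restrictions of $\bG_m$ along finite \'etale covers. We have $H^1(A,P)=0$ for $A\in\{R,R_\fp,K\}$.

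Part (a) is due to Colliot-Th\'el\`ene and Sansuc \cite{CTS87}. It follows from this vanishing, from the injectivity of $H^1(R,T)\to H^1(K,T)$ (see \cite[4.1]{CTS87}), and from that of
$H^2(R,P)\to H^2(K,P)$, which is a statement about the Brauer groups of regular rings.

For (b), embed $Z$ into $G\times P$ by $x\mapsto(x,x^{-1})$, set $G_1:=(G\times P)/Z$, and let $\nu\colon G_1\to T$ be the second projection. The group $G_1$ is reductive. The first projection
$G_1\to\ov G$ has kernel $P$, so it is surjective on $K$-points. For $A$ as above, the connecting map $\partial'\colon T(A)\to H^1(A,Z)$ is surjective, and its kernel is the image of $P(A)$, which lies in
$\nu(G_1(A))$. If $g\in G_1(K)$ has image $\ov g\in\ov G(K)$, then $\partial'(\nu(g))=-\partial(\ov g)$. Hence $\partial'$ induces an isomorphism
\[
T(K)/\nu(G_1(K))\ \xrightarrow{\ \sim\ }\ H^1(K,Z)/\partial(\ov G(K))
\]
that carries the image of $T(A)$ onto that of $H^1(A,Z)$. Thus, (b) is Theorem \ref{thm-main} applied to $\nu$.
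\end{proof}

\begin{cor}\label{lift}
An unramified $G$-torsor $E$ over $K$ whose induced $\ov G$-torsor extends to a torsor $\ov{\mathcal E}$ over $R$ extends to a $G$-torsor over $R$ that lifts $\ov{\mathcal E}$.
\end{cor}

\begin{proof}
The obstruction to lifting $\ov{\mathcal E}$ to a $G$-torsor lies in $H^2(R,Z)$ and vanishes over $K$. By Theorem \ref{central}~(a), a lift exists. We twist $G$ by this lift to reduce to the case when
$\ov{\mathcal E}$ is trivial. Then $E$ comes from some $z\in H^1(K,Z)$.

For a prime $\fp$ of height $1$, let $E_\fp$ be an extension of $E$ to $R_\fp$. Its induced $\ov G$-torsor is generically trivial, and hence is trivial by the Grothendieck--Serre conjecture for discrete valuation
rings \cite{Nis84}, \cite{Guo22}. Thus, $E_\fp$ comes from $H^1(R_\fp,Z)$, and so $z$ satisfies the assumption of Theorem \ref{central}~(b). Consequently, modulo $\partial(\ov G(K))$, the class $z$ comes from some
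$z_0\in H^1(R,Z)$. The $G$-torsor induced by $z_0$ is the sought extension.
\end{proof}

\begin{pp}\textbf{Proof of Theorem \ref{thm-GS}.}\label{pf-GS}
Let $\mathcal E$ be a generically trivial $G$-torsor over $R$. We apply Corollary \ref{lift} to the central isogeny $G^{\scn}\times\rad(G)\to G$, the trivial $(G^{\scn}\times\rad(G))$-torsor over $K$, and the extension
$\mathcal E$ of its induced $G$-torsor. We find that $\mathcal E$ lifts to a generically trivial $(G^{\scn}\times\rad(G))$-torsor over $R$. By \cite[4.1]{CTS87}, the $\rad(G)$-component of this lift is trivial. Thus,
$\mathcal E$ is induced from the $G^{\scn}$-component, which is generically trivial. \qed
\end{pp}

\begin{pp}\textbf{Proof of Theorem \ref{thm-purity}.}\label{pf-purity}
The first assertion is Corollary \ref{lift} with $Z$ the center of $G$. For the second, it then suffices to treat $G=\PGL_1(D)$ and, after twisting, $G=\PGL_n$. This case is a known consequence of purity for the Brauer group
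(compare with \cite{AW15}), and we recall the argument.

Let $A$ be a central simple $K$-algebra of degree $n$ that extends to an Azumaya algebra over each $R_\fp$. By \cite[Thm.~1.2]{Ces19} and \cite[II, Thm.~1]{Gab81}, it is Brauer equivalent to $B_K$ for some Azumaya $R$-algebra $B$.
Thus, $A^{\mathrm{op}}\cong\operatorname{End}_{B_K}(N)$ for a finitely generated left $B_K$-module $N$. Since $R$ is regular and $B$ is separable over $R$, a finitely generated $B$-module with generic fiber $N$ has a finite resolution
by finitely generated projective $B$-modules. Hence $\dim_KN$ is the difference of the $R$-ranks of two such projective modules. Since $B$ is simple modulo the maximal ideal of $R$, the one of smaller rank is a direct summand of the other.
The complement $N_0$ is projective with $(N_0)_K\cong N$, and $\operatorname{End}_B(N_0)^{\mathrm{op}}$ is an Azumaya $R$-algebra that extends $A$. \qed
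\end{pp}

\end{document}
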